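\documentclass{amsart}

\usepackage{enumerate}
\usepackage{amssymb}

\title[Cone groups and archipelago groups]{Cone groups and archipelago groups are classified by cardinality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\GS}{\mathbb{GS}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\lf}{\leq_{\mathrm{lf}}}
\newcommand{\Red}{\operatorname{Red}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\rk}{\operatorname{rk}}
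\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\keywords{fundamental group, Griffiths space, harmonic archipelago, locally free group, cohomological dimension}
\subjclass[2020]{Primary 20E05, 55Q52; Secondary 03E75, 20E06, 20J05}

\begin{abstract}
We show that the fundamental groups of the $\kappa$-fold Griffiths cones, for all cardinals $\kappa\geq 2$, and the archipelago groups of all sequences of nontrivial groups are determined up to isomorphism by their cardinality alone. In particular the archipelago groups of $\Z/2$ and of $\Z$ are isomorphic, as conjectured by Conner, Hojka and Meilstrup. Each of these groups is the unique saturated locally free group of its cardinality, and it includes a copy of every locally free group of at most that cardinality. The proof uses a new structure theorem for locally free groups, which also implies that they all have cohomological dimension at most $2$.
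\end{abstract}

\maketitle

\section{Introduction}

Joining two cones over the Hawaiian earring at the wild points of their bases produces the space $\GS_2$ of Griffiths \cite{G}. Each half is contractible, yet the fundamental group has the cardinality of the continuum. The metric wedge of $\kappa$ such cones is denoted $\GS_\kappa$. A related family of groups comes from the harmonic archipelago of Bogley and Sieradski \cite{BS}. The \emph{archipelago group} of a sequence $\{G_n\}_{n\in\omega}$ of groups is
\[
\Ar(\{G_n\}_{n\in\omega})=\circledast_{n\in\omega}G_n\big/\langle\langle *_{n\in\omega}G_n\rangle\rangle,
\]
the group of infinite words in the $G_n$ modulo the finite ones \cite{CHM}. We write $\Ar(G)$ when every $G_n$ is $G$. The harmonic archipelago has fundamental group $\Ar(\Z)$.

Corson proved that $\pi_1(\GS_\kappa)\simeq\pi_1(\GS_2)$ for $2\leq\kappa\leq 2^{\aleph_0}$ \cite{Cor1}. He also proved that this group is isomorphic to $\Ar(\Z)$ \cite{Cor1,Cor3}, and to $\Ar(\{G_n\}_{n\in\omega})$ whenever the $G_n$ have no involutions and $1<|G_n|\leq 2^{\aleph_0}$ \cite{Cor2}. These results leave two questions. The first is whether involutions matter: Conner, Hojka and Meilstrup conjectured that $\Ar(\Z/2)\simeq\Ar(\Z)$ \cite{CHM}, and the question is recorded as open in \cite{Cor3}. The second is how the groups compare with each other above the continuum. We answer both. For a sequence of cardinals put $\limsup_n\mu_n=\min_m\sup_{n\geq m}\mu_n$.

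\begin{bigtheorem}\label{classification}
Let $\kappa,\mu\geq 2$ be cardinals and let $\{G_n\}_{n\in\omega}$ be any sequence of nontrivial groups.
\begin{enumerate}
\item $\pi_1(\GS_\kappa)\simeq\pi_1(\GS_\mu)$ if and only if $\kappa^{\aleph_0}=\mu^{\aleph_0}$.
\item $\Ar(\{G_n\}_{n\in\omega})\simeq\pi_1(\GS_\kappa)$ if and only if $(\limsup_n|G_n|)^{\aleph_0}=\kappa^{\aleph_0}$.
\end{enumerate}
In particular $\Ar(\Z/2)\simeq\Ar(\Z)\simeq\pi_1(\GS_2)$.
\end{bigtheorem}

The cardinals being compared are the cardinalities of the groups, so no other invariant exists. Part (1) gives, for example, $\pi_1(\GS_{\beth_\omega})\simeq\pi_1(\GS_{\beth_\omega^+})$.

The isomorphisms of \cite{Cor1,Cor2,Cor3} are built by pairing words of one group with words of the other. We keep their back-and-forth strategy but apply it to an abstract property of the groups. Call a subgroup $A$ of a locally free group $G$ a \emph{local free factor}, and write $A\lf G$, if for every finite $S\subseteq G$ we have $\langle A,S\rangle=A*F$ with $F$ free of finite rank. Call $G$ \emph{$\lambda$-saturated} if, whenever $A\lf G$ with $|A|<\lambda$, and $A\lf B$ with $B$ locally free and countably generated over $A$, the inclusion $A\to G$ extends to an isomorphism from $B$ onto a local free factor of $G$. An uncountable locally free group $G$ is \emph{saturated} if it is $|G|$-saturated.

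\begin{bigtheorem}\label{characterization}
For $\kappa\geq2$ the group $\pi_1(\GS_\kappa)$ is, up to isomorphism, the only saturated locally free group of cardinality $\kappa^{\aleph_0}$.
\end{bigtheorem}

Local freeness of archipelago groups is due to Herfort and Hojka \cite{HH} (see also \cite{BG}), and Hojka showed that every \emph{countable} locally free group embeds in $\Ar(\Z)$ \cite{Ho}. We can determine all of the subgroups.

\begin{bigtheorem}\label{universal}
For $\kappa\geq 2$, a group embeds in $\pi_1(\GS_\kappa)$ if and only if it is locally free and has cardinality at most $\kappa^{\aleph_0}$. The image of the embedding can be taken to be a local free factor.
\end{bigtheorem}

These three theorems depend on a fourth, which makes no mention of infinite words.

\begin{bigtheorem}\label{countable}
Let $G$ be a locally free group of any cardinality.
\begin{enumerate}
\item If $A\lf G$ and $S\subseteq G$ is countable, then there is a $B\lf G$ which includes $A\cup S$ and is countably generated over $A$.
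\item The cohomological dimension of $G$ is at most $2$.
\end{enumerate}
\end{bigtheorem}

The standard direct limit estimate bounds the cohomological dimension by $n+2$ when $|G|=\aleph_n$. We do not know of an earlier bound that is independent of $|G|$. One ingredient of the proof, Lemma \ref{kernel}, is a form of a theorem of Jaikin-Zapirain \cite{Ja}, for which we give a short direct argument. From Corson's papers we use the description of $\pi_1(\GS_\kappa)$ by words, but none of the isomorphisms between different groups of words.

Section \ref{lff} collects basic facts about local free factors. Section \ref{structure} proves Theorem \ref{countable} and deduces that saturated groups are unique and universal. In Section \ref{words} we place the cone and archipelago groups in a common framework and find many local free factors in them. In Section \ref{saturation} we prove that they are saturated and obtain Theorems \ref{classification}, \ref{characterization} and \ref{universal}.

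\section{Local free factors}\label{lff}

Let $I_G$ denote the augmentation ideal of $\Z G$. We use without comment that free groups of finite rank are Hopfian. We also need the following classical criterion (see \cite{Coh}, and \cite{Di} for a more general result).

\begin{lemma}\label{summand}
Let $C$ be a free group of finite rank and $H\leq C$. If the left ideal $\Z C\,I_H$ is a direct summand of $I_C$, then $H$ is a free factor of $C$.
\end{lemma}

For a right $\Z G$-module $M$ and $A\leq G$ put
\[
\Omega_M(A)=M\otimes_{\Z A}I_A\simeq M\otimes_{\Z G}\Z G\,I_A .
\]
Homomorphisms from $\Z G\,I_A$ to a left $\Z G$-module correspond to derivations from $A$ to that module. This gives the following standard facts.
\begin{itemize}
\item $\Omega_M$ takes directed unions to direct limits.
\item $\Omega_M(\langle A,B\rangle)$ is generated by the images of $\Omega_M(A)$ and $\Omega_M(B)$.
\item $\Omega_M(A*_HB)$ is the pushout of $\Omega_M(A)\leftarrow\Omega_M(H)\to\Omega_M(B)$. In particular $\Omega_M(A*B)=\Omega_M(A)\oplus\Omega_M(B)$.
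\end{itemize}
Also $H_1(A;M)$ is the kernel of the natural map $\Omega_M(A)\to M$. Hence, for $A\leq B$, the maps $\Omega_M(A)\to\Omega_M(B)$ and $H_1(A;M)\to H_1(B;M)$ have the same kernel.

\begin{lemma}\label{equivalent}
For a subgroup $A$ of a locally free group $G$ the following are equivalent.
\begin{enumerate}
\item $A\lf G$.
\item $\Omega_M(A)\to\Omega_M(G)$ is injective for every right $\Z G$-module $M$.
\item $A\cap C$ is a free factor of $C$ for every finitely generated $C\leq G$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) holds then $G$ is a directed union of groups $A*F$, and (2) follows.

Assume (2). Let $C\leq G$ be finitely generated and $H=A\cap C$. Given a right $\Z C$-module $M'$, put $M=M'\otimes_{\Z C}\Z G$. As a $\Z A$-module, $M$ has the direct summand $M'\otimes_{\Z H}\Z A$, so $H_1(H;M')\to H_1(A;M)$ is injective by Shapiro's lemma. The composite to $H_1(G;M)$ is injective by (2), and it factors through $H_1(C;M')$. Thus $H_1(H;M')\to H_1(C;M')$ is injective for every $M'$. Taking $M'=\Z$ shows that $H$ has finite rank. Since $I_C$ is free, injectivity for all $M'$ says that $I_C/\Z C\,I_H$ is flat. This module is finitely presented, hence projective, and Lemma \ref{summand} gives (3).

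Assume (3), and let $B=\langle A,S\rangle$ with $S$ finite. Write $B=\langle A,b_1,\dots,b_r\rangle$ with $r$ least possible, and let $F_r$ be free on $r$ symbols mapping to the $b_i$. For finitely generated $A'\leq A$ put $C=\langle A',b_1,\dots,b_r\rangle$ and write $C=(A\cap C)*F'$. Then $B=\langle A,F'\rangle$, so $\rk F'\geq r$. The surjection $(A\cap C)*F_r\to C$ therefore has domain of rank at most $\rk C$, so it is injective. As $A'$ was arbitrary, $A*F_r\to B$ is an isomorphism.
\end{proof}

\begin{lemma}\label{formal}
Let $G$ be locally free.
\begin{enumerate}[(i)]
\item Every free factor of $G$, including the trivial subgroup, is a local free factor.
\item If $A\lf B\lf G$ then $A\lf G$. If $A\leq B\leq G$ and $A\lf G$ then $A\lf B$.
\item The union of a chain of local free factors of $G$ is a local free factor.
\item If $A\lf G$ and $B$ is a locally free group including $A$, then $B*_AG$ is locally free and $B\lf B*_AG$.
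\end{enumerate}
\end{lemma}

\begin{proof}
The second half of (ii) is immediate from the definition. The rest of (i)--(iii) follows from Lemma \ref{equivalent} (2). In (iv), the group $B*_AG$ is a directed union of groups $B*_A(A*F)=B*F$ with $F$ free. So it is locally free and Lemma \ref{equivalent} (2) applies.
\end{proof}

\section{Theorem \ref{countable}}\label{structure}

We first treat the case $A=1$. The plan is to find a countable subgroup $G_0$ such that, for cofinally many finitely generated $C\leq G$, the double of $C$ along $C\cap G_0$ embeds in $G$. Freeness of the double will give condition (2) of Lemma \ref{equivalent}. The embedding is detected by derivations into vector spaces over a division ring, which are the subject of subsection \ref{derivations}. In subsection \ref{closing} we construct $G_0$ and pass to general $A$. Subsection \ref{backforth} contains the back-and-forth argument.

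\subsection{Derivations}\label{derivations}

Fix a locally free group $G$. Free groups are bi-orderable and bi-orderability is a local property, so we may fix a bi-invariant order on $G$. Let $\D$ be the Mal'cev--Neumann ring of formal sums $u=\sum_g u_gg$ with $u_g\in\Q$ and well-ordered support. For $u,v\in\D$ and $h\in G$, only finitely many $g$ have $u_{hg^{-1}}v_g\neq0$, and $\D$ is a division ring \cite{Ne}. For $C\leq G$ the series supported in $C$ form a division subring $\D_C$. Elements of $G$ from distinct cosets $gC$ are right linearly independent over $\D_C$, as one sees by comparing supports.

Put $\V(C)=\Omega_\D(C)$, a left $\D$-vector space. The map $d:C\to\V(C)$ given by $dg=1\otimes(g-1)$ is a derivation, that is, $d(gh)=dg+g\,dh$. If $C$ is free then $d$ takes a basis of $C$ to a basis of $\V(C)$.

For the Linnell division ring in place of $\D$, the next lemma follows from \cite[Theorem 1.1]{Ja}.

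\begin{lemma}\label{kernel}
Let $C\leq G$ be finitely generated, let $\delta:C\to Y$ be a derivation into a finite dimensional left $\D$-vector space, and let $K$ be the subgroup $\{g\in C\mid\delta g=0\}$. Then $\V(K)\to\V(C)$ is injective.
\end{lemma}

\begin{proof}
Unadorned tensor products are over $\Q$. For a left $\Q C$-module $N$ put
\[
T(N)=\Tor_1^{\Q C}(\D,N)=H_1(C;\D\otimes N),
\]
where $c(u\otimes z)=uc^{-1}\otimes cz$. If $y_1,\dots,y_n$ is a basis of $C$ then, for any left module $P$,
\[
H_1(C;P)=\Bigl\{(p_i)\in P^n\Bigm|\sum_i(y_i-1)p_i=0\Bigr\}.
\]
In particular $T$ is left exact.

We claim that $T(\D\otimes N)=0$ for every $N$, where $C$ acts diagonally on the left of $\D\otimes N$. For $h\in G$ define
\[
\D\otimes\D\otimes N\to\Q G\otimes N,\qquad u\otimes v\otimes z\mapsto\sum_g u_{hg^{-1}}v_g\,g\otimes z .
\]
The sum is finite. The map is equivariant for the action $c(u\otimes v\otimes z)=uc^{-1}\otimes cv\otimes cz$ and the diagonal action on $\Q G\otimes N$. The target is a free $\Q C$-module, so its first homology vanishes. As $h$ varies these maps are jointly injective, since $(hg^{-1},g)$ runs over $G\times G$. The description of $H_1$ now proves the claim. Since $Y$ is a finite sum of copies of $\D$, we get $T(Y^{\otimes m})=0$ for all $m\geq1$.

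Now $\delta g=\delta g'$ if and only if $gK=g'K$. Define $\rho_m:\Q[C/K]\to Y^{\otimes m}$ by $\rho_m(gK)=(\delta g)^{\otimes m}$, so that $\rho_0$ is the augmentation. Put $Q_m=\bigcap_{j<m}\ker\rho_j$. Expanding $(\delta c+c\,\delta g)^{\otimes m}$ shows that $\rho_m(cq)-c\rho_m(q)$ is a linear function of $\rho_0(q),\dots,\rho_{m-1}(q)$. Hence each $Q_m$ is a submodule and $\rho_m$ embeds the module $Q_m/Q_{m+1}$ in $Y^{\otimes m}$. By left exactness $T(Q_1)=T(Q_m)$ for all $m\geq1$.

Moreover $\bigcap_mQ_m=0$. Indeed, suppose that $\sum a_ig_iK$ lies in every $Q_m$, with the $g_iK$ distinct. Choose a $\Q$-linear $\ell:Y\to\Q$ taking distinct values at the $\delta g_i$. Then $\sum a_i\ell(\delta g_i)^m=0$ for all $m\geq 0$, so all $a_i$ vanish. Consequently
\[
T(Q_1)\subseteq\bigcap_m(\D\otimes Q_m)^n=0 .
\]
The lemma follows by applying $\D\otimes_{\Q C}-$ to the exact sequence
\[
0\to\Q C\,I_K\to\Q\otimes_\Z I_C\to Q_1\to0. \qedhere
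\]
\end{proof}

For $H\leq C$ let $\D\,dH$ be the span of $dH$ in $\V(C)$. If $H\leq C\leq G$ are finitely generated put
\[
\cl_C(H)=\{g\in C\mid dg\in\D\,dH\}.
\]
This is a subgroup which includes $H$ and grows with $C$. Let $\cl(H)$ be the union over all $C$.

\begin{lemma}\label{closure}
We have $\rk\cl_C(H)\leq\rk H$, and $\cl(H)$ is countable.
\end{lemma}

\begin{proof}
Lemma \ref{kernel}, applied to $C\to\V(C)/\D\,dH$, embeds $\V(\cl_C(H))$ in $\D\,dH$. This proves the inequality. Thus $\cl(H)$ is a directed union of groups of rank at most $r=\rk H$.

That such a locally free group is countable is a result of Mal'cev (see \cite[Lemma 2.2]{Ni}); we recall a proof. Every finitely generated subgroup of $G$ embeds in $SL_2(\Q)$, so $G$ embeds in $SL_2$ of an ultrapower of $\Q$. Any finitely many entries of matrices from $\cl(H)$ lie in a field generated by $4r$ elements. So all the entries together generate a field of transcendence degree at most $4r$ over $\Q$, and such a field is countable.
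\end{proof}

\subsection{Countable extensions}\label{closing}

\begin{proposition}\label{absolute}
Every countable subset of a locally free group $G$ is included in a countable local free factor.
\end{proposition}

\begin{proof}
For finitely generated $H\leq G$, the finitely generated groups $C$ with $H\leq C\leq G$ fall into countably many classes under isomorphisms fixing $H$ pointwise. This is because a class is determined by a rank and a finite list of words. Using this and Lemma \ref{closure}, we close off in $\omega$ steps to get a countable $G_0\leq G$ which includes the given set and satisfies, for every finitely generated $H\leq G_0$:
\begin{enumerate}[(a)]
\item $\cl(H)\leq G_0$;
\item every finitely generated $C$ with $H\leq C\leq G$ admits an embedding into $G_0$ fixing $H$ pointwise.
\end{enumerate}

For finitely generated $C\leq G$ put $Y(C)=\V(C)/\D\,d(C\cap G_0)$. Let $C_0\leq G$ be finitely generated. Among the groups $\langle C_0,S\rangle$ with $S\subseteq G_0$ finite, choose one, $C$, for which $\dim Y(C)$ is least. Put $H=C\cap G_0$ and let $\delta:C\to Y(C)$ be induced by $d$.

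Choose a finitely generated $H_0\leq H$ with $\D\,dH_0=\D\,dH$ in $\V(C)$. By (a) we have $H\leq\cl_C(H_0)\leq C\cap G_0=H$. Thus $H$ is finitely generated, and $\delta x\neq0$ for all $x\in C\setminus H$.

By (b) let $C'\leq G_0$ be a copy of $C$ over $H$, and put $L=\langle C,C'\rangle$. The map $Y(C)\to Y(L)$ is onto, because $dC'$ vanishes in $Y(L)$. By minimality it is an isomorphism. So $\delta$ extends to a derivation $L\to Y(C)$ which vanishes on $C'$.

We claim that $C*_HC'\to L$ is injective. Otherwise take a nontrivial element of the kernel with the least number of syllables. After conjugating, it has the form $x_1y_1\cdots x_ny_n$ with $n\geq1$, $x_i\in C\setminus H$ and $y_i\in C'\setminus H$. Let $g_i\in L$ be the product $x_1y_1\cdots x_{i-1}y_{i-1}$. Applying $\delta$ gives
\[
\sum_{i=1}^n g_i\,\delta x_i=0 .
\]
We have $Y(C)=\D\otimes_{\D_C}Y_0$, where $Y_0=\D_C\otimes_{\Z C}(I_C/\Z C\,I_H)$, and each $\delta x_i$ is a nonzero element of $1\otimes Y_0$. So the $g_i$ are right linearly dependent over $\D_C$. Hence $z=g_i^{-1}g_j$ lies in $C$ for some $i<j$. Then $(z^{-1}x_i)y_i\cdots x_{j-1}y_{j-1}$ lies in the kernel and has fewer than $2n$ syllables. It is nontrivial in $C*_HC'$, since $y_i\cdots x_{j-1}y_{j-1}$ does not belong to the factor $C$. This contradiction proves the claim.

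Therefore $C*_HC'$ is free. Let $M$ be a right $\Z G$-module. Make $C*_HC'$ act on $M$ through the retraction onto $C$ which identifies $C'$ with $C$. In the Mayer--Vietoris sequence
\[
0=H_2(C*_HC';M)\to H_1(H;M)\to H_1(C;M)\oplus H_1(C';M)
\]
the two components of the last map have the same kernel. Hence $\Omega_M(C\cap G_0)\to\Omega_M(C)$ is injective. Such groups $C$ are cofinal among the finitely generated subgroups of $G$, so $\Omega_M(G_0)\to\Omega_M(G)$ is injective. By Lemma \ref{equivalent}, $G_0\lf G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{countable}]
(1) Let $g\mapsto g'$ be an isomorphism from $G$ to a second copy $G'$, and form the double $\widehat G=G*_AG'$. It is locally free by Lemma \ref{formal} (iv). By Proposition \ref{absolute} we can choose countable subgroups $P_0\leq P_1\leq\cdots$ of $G$, with $S\subseteq P_0$, and countable $L_k\lf\widehat G$ such that
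\[
\langle P_k,P_k'\rangle\leq L_k\leq\langle P_{k+1},P_{k+1}'\rangle .
\]
Put $P=\bigcup_kP_k$. Then $\widehat P=\langle P,P'\rangle=\bigcup_kL_k$ is a local free factor of $\widehat G$. Normal forms show that $\widehat P=P*_{P\cap A}P'$.

We show that $B=\langle A,P\rangle$ is a local free factor of $G$. Let $M$ be a right $\Z G$-module, and let $\widehat G$ act on it through the folding map $\widehat G\to G$. Take $\xi\in\Omega_M(B)$ vanishing in $\Omega_M(G)$. It is the sum of the images of some $u\in\Omega_M(A)$ and $v\in\Omega_M(P)$. Let $v'\in\Omega_M(P')$ be the copy of $v$. In $\Omega_M(\widehat G)$ both $v$ and $v'$ equal $-u$. Since $\widehat P\lf\widehat G$, it follows that $v=v'$ in $\Omega_M(\widehat P)$. This last group is a pushout, so $v$ is the image of an element of $\Omega_M(P\cap A)$. Hence $\xi$ comes from $\Omega_M(A)$. As $A\lf G$, we get $\xi=0$, and Lemma \ref{equivalent} applies.

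(2) By (1) and Lemma \ref{formal}, $G$ is the union of a continuous well-ordered chain of local free factors $A_\alpha$, with $A_0=1$ and $A_{\alpha+1}$ countably generated over $A_\alpha$. Put $M_\alpha=\Z G\,I_{A_\alpha}$. The group $A_{\alpha+1}$ is an ascending union of groups $A_\alpha*F_n$, $n\in\omega$, with $F_n$ free. So $M_{\alpha+1}/M_\alpha$ is an ascending union of countably many free modules, the $n$-th being isomorphic to $\Z G\,I_{F_n}$. Such a union has projective dimension at most $1$. By Auslander's lemma \cite{Au}, the same bound holds for $I_G=\bigcup_\alpha M_\alpha$. Hence the trivial module $\Z$ has projective dimension at most $2$.
\end{proof}

\subsection{Saturated groups}\label{backforth}

With Theorem \ref{countable} available, the argument of J\'onsson \cite{Jo} for homogeneous universal structures can be carried out.

\begin{proposition}\label{unique}
Let $G$ be a saturated locally free group of cardinality $\lambda$.
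\begin{enumerate}
\item Every locally free group $H$ with $|H|\leq\lambda$ is isomorphic to a local free factor of $G$.
\item If $H$ is also saturated of cardinality $\lambda$, then $H\simeq G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider isomorphisms $f:A\to A'$ with $A\lf H$, $A'\lf G$ and $|A|<\lambda$. Given $h\in H$, Theorem \ref{countable} provides $B\lf H$ which includes $A\cup\{h\}$ and is countably generated over $A$. We have $A\lf B$, so saturation extends $f$ to an isomorphism from $B$ onto a local free factor of $G$. If $H$ is saturated of cardinality $\lambda$, we can symmetrically put any element of $G$ into the range.

Start with the map between trivial subgroups and proceed for $\lambda$ steps, taking unions at limits by Lemma \ref{formal} (iii). At step $\alpha<\lambda$ the domain has cardinality at most $|\alpha|+\aleph_0<\lambda$. Running through the elements of $H$ proves (1). Running alternately through those of $H$ and $G$ proves (2).
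\end{proof}

\section{The word groups}\label{words}

\subsection{Hereditary families}

Fix a sequence $\{G_n\}_{n\in\omega}$ of nontrivial groups. A \emph{letter of level $n$} is a nontrivial element of $G_n$. A \emph{word} is a function $W$ from a totally ordered set $\overline W$ of \emph{positions} to the letters, having finitely many positions of each level. We identify words which differ by an order isomorphism of their domains, and write $\equiv$ for this identification. Concatenation and inversion have their usual meanings, a \emph{subword} is a restriction to an interval, and $E$ is the empty word.

Write $W\sim U$ if for each $N$ the restrictions of $W$ and $U$ to the levels at most $N$ are equal in $G_0*\cdots*G_N$. The classes form the group $\circledast_nG_n$. A word is \emph{reduced} if no nonempty subword is $\sim E$ and no two neighboring positions have the same level. Let $\Red$ be the set of reduced words. The following is due to Eda \cite[Theorem 1.4, Corollary 1.7]{E}; see also \cite[Section 2]{Cor2}.

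\begin{lemma}\label{eda}
Every $\sim$ class contains a unique reduced word. If $U,V\in\Red$ then one of the following holds for suitable words $U_0,V_0,Z$:
\begin{enumerate}[(i)]
\item $U\equiv U_0Z$, $V\equiv Z^{-1}V_0$, and $U_0V_0$ is reduced;
\item $U\equiv U_0aZ$ and $V\equiv Z^{-1}bV_0$, where $a,b$ are letters of the same level with $ab\neq1$, and $U_0(ab)V_0$ is reduced.
\end{enumerate}
\end{lemma}

Call a subset of $\Red$ \emph{hereditary} if it contains all one-letter words and is closed under subwords and inverses. Fix a hereditary $\N$ and put
\[
\Gamma=\circledast_nG_n/\langle\langle\N\rangle\rangle .
\]
Let $[[W]]$ denote the class of $W$ in $\Gamma$. Deleting finitely many letters from a word does not change its class. Thus every element of $\Gamma$ is represented, for each $N$, by a reduced word all of whose levels are at least $N$.

If $\N$ consists of the words of length at most one, then $\Gamma=\Ar(\{G_n\}_{n\in\omega})$.

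For the cone groups, let $G_n$ be free on $\{a_{\alpha,n}\}_{\alpha<\kappa}$. By \cite[Section 2]{Cor1}, $\pi_1(\GS_\kappa)$ is the quotient of $\circledast_nG_n$ by the normal closure of the subgroups $\circledast_n\langle a_{\alpha,n}\rangle$, $\alpha<\kappa$. (To obtain the words of \cite{Cor1}, spell out each of our letters in the $a_{\alpha,n}^{\pm1}$.) So $\Gamma\simeq\pi_1(\GS_\kappa)$ when $\N$ consists of the one-letter words together with the reduced words whose letters all lie in $\bigcup_n\langle a_{\alpha,n}\rangle$ for a single $\alpha$.

For a hereditary $\Sc\supseteq\N$, let $\Gamma(\Sc)$ be the group with generators $t_W$, $W\in\Sc$, and relations
\begin{equation}\label{relations}
t_W=t_Ut_V\ \ (W\equiv UV),\qquad t_{W^{-1}}=t_W^{-1},\qquad t_W=1\ \ (W\in\N).
\end{equation}
There is a natural homomorphism $\Gamma(\Sc)\to\Gamma$ sending $t_W$ to $[[W]]$. By Lemma \ref{eda} the map $W\mapsto t_W$ is a homomorphism from the group of reduced words to $\Gamma(\Red)$, and it kills $\N$. So $\Gamma(\Red)\to\Gamma$ is an isomorphism. Note also that $\Gamma(\N)$ is trivial. The groups $\Gamma(\Sc)$ play the role of the fine subgroups in \cite{Cor1,Cor2}.

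\subsection{Matches}

A \emph{match} from $W$ to $W'$ is a bijection $\theta$ from a nonempty interval of $\overline W$ to an interval of $\overline{W'}$, together with a sign $\epsilon=\pm1$. We require that $W'(\theta i)=W(i)^\epsilon$, and that $\theta$ preserve order if $\epsilon=1$ and reverse it if $\epsilon=-1$. Inverses and nonempty composites of matches are matches.

\begin{lemma}\label{rigid}
Suppose that two matches from $W$ to $W'$ have the same sign. If they agree at one position, or if they have the same domain and range, then they agree wherever both are defined.
\end{lemma}

\begin{proof}
Suppose that both send $i$ to $i'$ and have sign $1$. If $j$ is the $k$-th position of level $n$ above (or below) $i$ and lies in both domains, then both send $j$ to the $k$-th position of level $n$ above (or below) $i'$. For sign $-1$, interchange the directions in $W'$. If the domains and ranges coincide, count from the ends of these intervals instead.
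\end{proof}

The next lemma is an analogue for words of the finite orbit part of Imanishi's theorem on systems of interval isometries (see \cite{GLP}).

\begin{lemma}\label{refine}
Let $\Theta$ be a finite set of matches from a word $W$ to itself. Then $\overline W$ has a partition into finitely many intervals such that the domain and range of each $\theta\in\Theta$ are unions of parts and $\theta$ maps parts onto parts.
\end{lemma}

\begin{proof}
We may assume that $\Theta$ is closed under inverses. Partition $\overline W$ into finitely many intervals, called \emph{cells}, so that the domain of each $\theta\in\Theta$ is a union of cells. By a \emph{composite} we mean a finite composite of members of $\Theta$, including the identity. Declare two positions equivalent if the same composites are defined at both, and each of these sends the two positions into a common cell. The members of $\Theta$ map classes onto classes.

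Fix a position $i$ with class $J$. For a composite $\gamma$ defined at $i$, let $K_\gamma$ be the preimage under $\gamma$ of the cell containing $\gamma i$. Whether a member of $\Theta$ is defined at a position depends only on its cell, so induction on the length of composites gives $J=\bigcap_\gamma K_\gamma$. In particular $J$ is an interval. It has only finitely many images under composites, because $\gamma i$ has the same level as $i$. Only finitely many classes are initial or terminal in their cells. It is therefore enough to show that some $\gamma J$ is initial or terminal in its cell.

Suppose not. Say that an interval \emph{surrounds} $J$ if it includes $J$ and has points both below and above $J$. This property is preserved by finite intersections. By assumption each $\gamma J$ is surrounded by its cell. We check by induction that $K_\gamma$ surrounds $J$. If $\gamma=\theta\gamma'$ then $\gamma'(K_{\gamma'})$ lies in a cell, so $\gamma$ is defined on $K_{\gamma'}$. Both $\gamma(K_{\gamma'})$ and the cell of $\gamma i$ surround $\gamma J$, and the preimage of their intersection lies in $K_\gamma$.

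Choose finitely many composites $\gamma_1,\dots,\gamma_s$, including the identity, which realize all possible pairs $(\gamma i,\text{ sign of }\gamma)$. Then $K=\bigcap_tK_{\gamma_t}$ surrounds $J$. We show by induction that $K\subseteq K_\gamma$ for every $\gamma$ defined at $i$. If $\gamma=\theta\gamma'$ and $K\subseteq K_{\gamma'}$, then $\gamma$ is defined on $K$. By Lemma \ref{rigid} it agrees on $K$ with some $\gamma_t$, and so maps $K$ into one cell. Thus $K\subseteq J$, a contradiction.
\end{proof}

Involutions require attention only once more than other letters do in proving the next proposition, namely in the following observation.

\begin{lemma}\label{palindrome}
If $Z\equiv Z^{-1}$ then $[[Z]]=1$.
\end{lemma}

\begin{proof}
We may assume $Z\not\equiv E$. Let $\theta$ be a match of sign $-1$ from $\overline Z$ onto itself. By Lemma \ref{rigid}, $\theta^2$ is the identity. If $U$ is the restriction of $Z$ to $\{i\mid i<\theta i\}$, then $Z\equiv UU^{-1}$ or $Z\equiv UaU^{-1}$ for a letter $a$. In both cases $[[Z]]=1$.
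\end{proof}

\begin{proposition}\label{fine}
The group $\Gamma$ is locally free. For each hereditary $\Sc\supseteq\N$ the natural map $\Gamma(\Sc)\to\Gamma$ is injective, and its image is a local free factor.
\end{proposition}

\begin{proof}
Put $A=\Gamma(\Sc)$. We first prove the following statement, which is modeled on the equational criterion for flatness.

\begin{itemize}
\item[$(*)$] Suppose that a finite system of equations with coefficients in $A$ has a solution $(g_1,\dots,g_r)$ in $\Gamma$. Then there are a free group $F$, a homomorphism $\pi:A*F\to\Gamma$ extending the natural map on $A$, and a solution in $A*F$ which $\pi$ sends to $(g_1,\dots,g_r)$.
\end{itemize}

Represent the $g_i$ by reduced words, and write the coefficients in terms of the generators of $A$. Since $\Gamma=\Gamma(\Red)$, the equations follow from a finite set $\mathcal R$ of relations of the form \eqref{relations}. Let $\mathcal E$ be the finite set of all reduced words mentioned so far, and concatenate one copy of each of them into a single word. Apply Lemma \ref{refine} to the following matches, omitting empty ones:
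\begin{itemize}
\item the identity of each copy;
\item for each relation $t_W=t_Ut_V$ in $\mathcal R$, the matches from the copies of $U$ and $V$ onto the corresponding parts of the copy of $W$;
\item for each relation $t_{W^{-1}}=t_W^{-1}$ in $\mathcal R$, the match of sign $-1$ from the copy of $W$ onto that of $W^{-1}$.
\end{itemize}
This writes each $W\in\mathcal E$ as a finite concatenation $Z_1\cdots Z_k$ of \emph{pieces}, compatibly with the concatenations and inversions in $\mathcal R$.

To each piece $Z$ we assign an element $z(Z)\in A*F$ depending only on its $\equiv$ class. If $Z\in\Sc$, let $z(Z)=t_Z$. If $Z\notin\Sc$ and $Z\equiv Z^{-1}$, let $z(Z)=1$. For each remaining pair $\{Z,Z^{-1}\}$ take a new free generator of $F$ as $z(Z)$, and its inverse as $z(Z^{-1})$. By Lemma \ref{palindrome} there is a homomorphism $\pi$, extending the natural map on $A$, with $\pi z(Z)=[[Z]]$ for all pieces. The elements $s_W=z(Z_1)\cdots z(Z_k)$ satisfy the relations $\mathcal R$. Also $\pi s_W=[[W]]$, and $s_W=t_W$ when $W\in\Sc$. This proves $(*)$.

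Applying $(*)$ to an equation $a=1$ with no unknowns shows that $A\to\Gamma$ is injective.

Let $C\leq\Gamma$ be finitely generated, and let $F_0\to C$ be a surjection from a free group of least rank. Suppose that it kills some $w\neq1$. By $(*)$ for $\Sc=\N$, the map $F_0\to\Gamma$ factors through a homomorphism to a free group which kills $w$. The image of $F_0$ there is free of smaller rank and maps onto $C$, a contradiction. So $\Gamma$ is locally free.

Finally let $M$ be a right $\Z\Gamma$-module and let $\xi\in\Omega_M(A)$ vanish in $\Omega_M(\Gamma)$. There are finitely generated $A'\leq A$ and $C\geq A'$ such that $\xi$ comes from an element of $\Omega_M(A')$ which vanishes in $\Omega_M(C)$. Apply $(*)$ to the equations which express generators of $A'$ in a basis of $C$. We obtain $\sigma:C\to A*F$ fixing $A'$ pointwise, with $\pi\sigma$ the inclusion of $C$. Let $A*F$ act on $M$ through $\pi$. Then $\xi$ vanishes in $\Omega_M(A*F)=\Omega_M(A)\oplus\Omega_M(F)$, so $\xi=0$. By Lemma \ref{equivalent}, $A\lf\Gamma$.
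\end{proof}

From now on we regard $\Gamma(\Sc)$ as a subgroup of $\Gamma$.

\section{Theorems \ref{classification}, \ref{characterization} and \ref{universal}}\label{saturation}

A \emph{ray} is a reduced word of order type $\omega$, and its \emph{tails} are its nonempty terminal subwords. Two rays are \emph{equivalent} if they have a common tail. Most of this section is devoted to the following.

\begin{proposition}\label{saturated}
Let $\lambda$ be uncountable. Suppose that there are $\lambda$ pairwise inequivalent rays, none of which has a tail in $\N$. Then $\Gamma$ is $\lambda$-saturated.
\end{proposition}

A countably generated extension $A\lf B$ is described by an infinite triangular system of equations. Such systems can be solved by nested infinite words; this device goes back to Higman \cite{Hig} and underlies the embedding theorem of \cite{Ho}. Our task is to arrange that the solution generates a copy of $B$ which is a local free factor. In subsection \ref{nested} we build the words, inserting at every stage markers which are trivial in $\Gamma$ and which involve previously unused rays. In subsection \ref{recognize} we show that the markers can be recognized wherever they occur. In subsection \ref{splitting} we use this to split off a free factor. The main theorems are deduced in subsection \ref{conclusion}.

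\subsection{Nested words}\label{nested}

Assume the hypothesis of Proposition \ref{saturated}. Let $A\lf\Gamma$ with $|A|<\lambda$, and let $A\lf B$ with $B$ locally free and countably generated over $A$. Then $B$ is an ascending union of groups $A*F(X_n)$ with $X_n$ finite. For each $x\in X_n$ fix an expression of $x$ as a nonempty product of nontrivial elements of $A$ and elements of $X_{n+1}^{\pm1}$. Treat the $X_n$ as disjoint sets of symbols, with union $X$. These expressions then form a presentation of $B$ over $A$ on the generators $X$.

For $a\in A$ and $N\in\omega$ choose a reduced word $R_{a,N}$, with all levels at least $N$, such that $[[R_{a,N}]]=a$. Let $\Sc_0$ be the smallest hereditary set which includes $\N$ and these words. A word has only countably many subwords which are rays, since such a subword is determined by its first position. So $\Sc_0\setminus\N$ contains fewer than $\lambda$ rays. We may therefore choose pairwise inequivalent rays $V_x$, for $x\in X$, none of which has a tail in $\Sc_0$.

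For $x\in X_n$ let $k=k(x)\geq5$ be four more than the length of the chosen expression for $x$. Choose integers $N_0<N_1<\cdots$ and letters $e_{x,0},\dots,e_{x,k}$, called \emph{separators}. We require that the levels of all separators be distinct, and lie in $[N_n,N_{n+1})$ when $x\in X_n$. Replacing $V_x$ by a tail, we may assume that its levels are at least $N_{n+1}$.

Let $\Sc_1$ consist of $\Sc_0$ and the subwords of the $V_x^{\pm1}$. Put $A_1=\Gamma(\Sc_1)$ and $B_1=B*_AA_1$. By Lemma \ref{formal}, $B_1$ is locally free and $B\lf B_1$. In $B_1$ we have
\[
x=u_{x,1}u_{x,2}\cdots u_{x,k},
\]
where $u_{x,1}=u_{x,k-1}=[[V_x]]$, $u_{x,2}=u_{x,k}=[[V_x]]^{-1}$, and $u_{x,3}\cdots u_{x,k-2}$ is the chosen expression for $x$. We now define words $W_x$ satisfying
\begin{equation}\label{recursion}
W_x\equiv e_{x,0}\,U_{x,1}\,e_{x,1}\,U_{x,2}\cdots U_{x,k}\,e_{x,k}.
\end{equation}
Here $U_{x,1}\equiv U_{x,k-1}\equiv V_x$ and $U_{x,2}\equiv U_{x,k}\equiv V_x^{-1}$. For $3\leq j\leq k-2$, the word $U_{x,j}$ is $R_{a,N_{n+1}}$ if $u_{x,j}=a\in A$, and is $W_y^{\epsilon}$ if $u_{x,j}=y^\epsilon$ with $y\in X_{n+1}$.

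To do this, start with the symbol $W_x$ and repeatedly substitute \eqref{recursion}, or its inverse, for the symbols $W_y^{\pm1}$. The result is a finitely branching ordered tree whose leaves are labeled by nonempty words in $\Sc_1$. Let $W_x$ be the concatenation of these labels from left to right. For $x\in X_n$ a leaf at depth $m$ uses only levels at least $N_{n+m-1}$. So $W_x$ is a word and \eqref{recursion} holds. The level of $e_{x,j}$ occurs exactly once in $W_x$.

The positions lying under a node of the tree form an interval of $\overline{W_x}$, which we call a \emph{block}. Blocks coming from leaves are \emph{constant}. The other blocks are \emph{variable}. A variable block $D$ labeled $W_y^\epsilon$ has a \emph{canonical match} from $\overline{W_y}$ onto $D$, of sign $\epsilon$. Its first five children spell a word of the form
\[
e\,V_y\,e'\,V_y^{-1}e'',
\]
with $e,e',e''$ letters, and so do its last five. We call these two intervals the \emph{ends} of $D$. The variable children of $D$ lie between its ends. Each position lies in exactly one constant block and in finitely many variable blocks.

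\begin{lemma}\label{isreduced}
Each $W_x$ is reduced.
\end{lemma}

\begin{proof}
Let $I\subseteq\overline{W_x}$ be a nonempty interval, and let $D$ be the smallest variable block including it. Either $I$ lies in a constant child of $D$, or it contains a separator child of $D$, whose level occurs only once in $D$. In both cases $W_x\upharpoonright I\not\sim E$, and $I$ does not consist of two positions of the same level.
\end{proof}

Let $\Sc_2$ consist of $\Sc_1$ and the subwords of the $W_x^{\pm1}$. By \eqref{recursion} there is a homomorphism
\[
\phi:B_1\to\Gamma(\Sc_2)
\]
which is the identity on $A_1$ and sends $x$ to $[[W_x]]$.

\subsection{Recognizing blocks}\label{recognize}

A \emph{cut} of a word $W$ is an initial interval of $\overline W$. Under inclusion the cuts form a complete total order with first element $\emptyset$ and last element $\overline W$. For cuts $c\leq c'$ let $W[c,c']$ be the subword between them, and put $W[c',c]\equiv W[c,c']^{-1}$. A nonempty interval $I$ has a lower and an upper cut, and we say that $I$ is \emph{adjacent} to these. The \emph{cuts of $I$} are these two and all those between them; the latter are \emph{inside} $I$. A match $\theta$ from $W$ to $W'$ induces a bijection from the cuts of its domain to those of its range, and $W'[\theta c,\theta c']\equiv W[c,c']$.

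Call a cut of $W_x$ \emph{deep} if it is inside infinitely many variable blocks, and \emph{shallow} otherwise.

\begin{lemma}\label{cuts}
Let $I\subseteq\overline{W_x}$ be a nonempty interval adjacent to the cut $c$.
\begin{enumerate}
\item If $c$ is shallow, then some nonempty subinterval of $I$ adjacent to $c$ lies in a constant block.
\item If $c$ is deep, then $c$ is inside a variable block $D$ such that the part of $D$ on the same side of $c$ as $I$ lies in $I$ and includes an end of $D$. In particular $W_x\upharpoonright I\notin\Sc_1$, and $I$ does not have order type $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every variable block begins and ends with a separator. This settles the case where $c$ is the first or last cut. Otherwise let $D$ be the smallest variable block having $c$ inside. Then $c$ is inside a constant child of $D$ or lies between two consecutive children, and the claim follows.

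(2) The variable blocks having $c$ inside form a chain $D_0\supset D_1\supset\cdots$ with empty intersection. Fix $i\in I$ and choose $m$ with $i\notin D_m$. The part of $D_m$ on the same side of $c$ as $I$ lies between $c$ and $i$, hence in $I$. It includes an end of $D_m$, since $c$ is inside a variable child of $D_m$. Thus $W_x\upharpoonright I$ has a subword $V_ye'$. This subword is not in $\Sc_0$ because $V_y\notin\Sc_0$. It has order type $\omega+1$, so it is not a subword of a ray or of the inverse of a ray.
\end{proof}

\begin{lemma}\label{canonical}
Let $\theta$ be a match from $W_y$ to $W_z$ whose domain includes an end of the block $\overline{W_y}$. Then $\theta$ is a restriction of the canonical match onto a block of $W_z$ labeled $W_y^{\pm1}$.
\end{lemma}

\begin{proof}
First let $I\subseteq\overline{W_z}$ be any interval with $W_z\upharpoonright I\equiv V_y$. Apply Lemma \ref{cuts} to the upper cut of $I$. It is shallow, so a terminal part of $I$ lies in a constant block $K$. The label of $K$ has a tail of $V_y$ as a subword. So this label is not in $\Sc_0$, is not any $V_x^{-1}$, and is not $V_x$ for $x\neq y$. Hence it is $V_y$, and $K$ is a child of a block $D$ labeled $W_y^{\pm1}$. The intervals $I$ and $K$ have the same upper cut, so one includes the other. They have the same finite number of positions of each level, so $I=K$.

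Put $k=k(y)$. If $D$ is labeled $W_y$, the letter just before $I$ is the separator $e_{y,0}$ or $e_{y,k-2}$ of $D$. If $D$ is labeled $W_y^{-1}$, it is the separator $e_{y,k}^{-1}$ or $e_{y,2}^{-1}$ of $D$. These four letters have different levels, since $k\geq5$. So the level of the letter before $I$ determines both the label of $D$ and the place of this letter in $D$.

Suppose that $\theta$ has sign $1$. Its domain includes the part $e_{y,j}U_{y,j+1}$ of \eqref{recursion} for $j=0$ or $j=k-2$, and the image of this part spells $e_{y,j}V_y$. By the above, the image lies in a block labeled $W_y$ whose canonical match agrees with $\theta$ at the separator $e_{y,j}$.

Suppose that $\theta$ has sign $-1$. Its domain includes $U_{y,j}e_{y,j}$ for $j=2$ or $j=k$, and the image spells $e_{y,j}^{-1}V_y$. So the image lies in a block labeled $W_y^{-1}$ whose canonical match agrees with $\theta$ at $e_{y,j}$. In both cases Lemma \ref{rigid} finishes the proof.
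\end{proof}

\subsection{Splitting off a free factor}\label{splitting}

\begin{lemma}\label{values}
There are a free group $F$, a homomorphism $\pi:B_1*F\to\Gamma(\Sc_2)$ extending $\phi$, and for each $x\in X$ a function $f_x$ from the cuts of $W_x$ to $B_1*F$ with the following properties. We write $f_x(c,c')=f_x(c)^{-1}f_x(c')$.
\begin{enumerate}[(i)]
\item $f_x(\emptyset)=1$ and $f_x(\overline{W_x})=x$.
\item $\pi f_x(c)=[[W_x[\emptyset,c]]]$.
\item If $\theta$ is the canonical match from $W_y$ onto a block of $W_x$, then $f_x(\theta c,\theta c')=f_y(c,c')$ for all cuts $c,c'$ of $W_y$.
\item If $c,c'$ are cuts of one constant block of $W_x$, then $f_x(c,c')$ is the element $[[W_x[c,c']]]$ of $A_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $v_{x,j}=u_{x,1}\cdots u_{x,j}$, with $v_{x,0}=1$. Let $c$ be a cut of $W_x$. If $c$ is adjacent to the separator $e_{x,j}$ in \eqref{recursion}, put $f_x(c)=v_{x,j}$. If $c$ is inside a constant $U_{x,j}$, put $f_x(c)=v_{x,j-1}[[U]]$, where $U$ is the part of $U_{x,j}$ below $c$. Otherwise $c$ is inside a variable $U_{x,j}\equiv W_y^\epsilon$ and corresponds to a cut $c'$ of $W_y$. In this case we draw an edge from $(x,c)$ to $(y,c')$ and demand that
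\begin{equation}\label{edge}
f_x(c)=\begin{cases}v_{x,j-1}\,f_y(c')&\text{if }\epsilon=1,\\ v_{x,j}\,f_y(c')&\text{if }\epsilon=-1.\end{cases}
\end{equation}

In the resulting graph on the pairs $(x,c)$, each vertex has at most one outgoing edge, and edges lead from $X_n$ to $X_{n+1}$. So the graph is a forest, and each component has at most one vertex with no outgoing edge. These are exactly the vertices at which a value has already been assigned. In each component without such a vertex choose some $(x,c)$. Let $f_x(c)$ be a new free generator of $F$, and let $\pi$ send it to $[[W_x[\emptyset,c]]]$. Now \eqref{edge} determines all remaining values uniquely.

Property (i) is immediate. Property (ii) holds at one vertex of each component and is preserved along edges in both directions. By (i), equation \eqref{edge} also holds at the two cuts adjacent to $U_{x,j}$. This gives (iii) for the children of the block $\overline{W_x}$, and the general case follows by composition. Property (iv) holds for the constant children of $\overline{W_x}$ by definition, and then for all constant blocks by (iii).
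\end{proof}

\begin{lemma}\label{coherent}
Let $x,z\in X$.
\begin{enumerate}
\item If $W_x[c_0,c_1]\in\Sc_1$, then $f_x(c_0,c_1)$ is the element $[[W_x[c_0,c_1]]]$ of $A_1$.
\item If $\theta$ is any match from $W_x$ to $W_z$, then $f_z(\theta c_0,\theta c_1)=f_x(c_0,c_1)$ for all cuts $c_0,c_1$ of its domain.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $c_0<c_1$. In each part we show that a certain function $h$ on the closed interval $[c_0,c_1]$ of cuts is constant. It is enough to show that for each $c\in[c_0,c_1]$, and each side of $c$ on which the interval continues, $h$ is constant between $c$ and some other cut on that side, inclusive. To see that this suffices, consider the supremum of the cuts $c$ such that $h$ is constant on $[c_0,c]$.

(1) Let $h(c)=f_x(c)[[W_x[c_0,c]]]^{-1}$. By Lemma \ref{cuts} (2), every cut in $[c_0,c_1]$ is shallow. The required local constancy follows from Lemma \ref{cuts} (1) and Lemma \ref{values} (iv).

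(2) Let $h(c)=f_z(\theta c)f_x(c)^{-1}$. Fix $c$, and let $I$ be the nonempty interval of positions between $c$ and one of $c_0,c_1$.

Suppose that $c$ is shallow. By Lemma \ref{cuts} (1) there is a nonempty $I'\subseteq I$ adjacent to $c$ with $W_x\upharpoonright I'\in\Sc_1$. For each cut $c'$ of $I'$ we have $W_z[\theta c,\theta c']\equiv W_x[c,c']\in\Sc_1$. Applying (1) to both words gives $h(c')=h(c)$.

Suppose that $c$ is deep. Take $D$ as in Lemma \ref{cuts} (2), and let $\alpha$ be the canonical match from $W_y$ onto $D$. The domain of $\theta\alpha$ includes an end of $\overline{W_y}$. By Lemma \ref{canonical}, $\theta\alpha$ is a restriction of a canonical match. Applying Lemma \ref{values} (iii) to that match and to $\alpha$ shows that $h$ is constant on the cuts of $D\cap I$. This is a nonempty interval adjacent to $c$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{saturated}]
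For $W\in\Sc_1$ put $\psi(t_W)=[[W]]\in A_1$. For $W\equiv W_x[c,c']$, with $c$ and $c'$ in either order, put $\psi(t_W)=f_x(c,c')$. By Lemma \ref{coherent} this is well defined for all $W\in\Sc_2$. It respects the relations \eqref{relations}, and so defines a homomorphism
\[
\psi:\Gamma(\Sc_2)\to B_1*F .
\]
By Lemma \ref{values} (i), $\psi\phi$ is the inclusion of $B_1$. By Lemma \ref{values} (ii), $\pi\psi$ is the identity. So $\phi$ and $\psi$ are both injective.

The image of $\psi$ lies between $B_1$ and $B_1*F$. By the Kurosh subgroup theorem it has $B_1$ as a free factor. Hence $\phi(B_1)$ is a free factor of $\Gamma(\Sc_2)$. Using Proposition \ref{fine} we get
\[
\phi(B)\lf\phi(B_1)\lf\Gamma(\Sc_2)\lf\Gamma .
\]
Thus $\phi$ restricts to an isomorphism from $B$ onto a local free factor of $\Gamma$ which is the identity on $A$.
\end{proof}

\subsection{Conclusion}\label{conclusion}

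It remains to count rays. Note that a word of order type $\omega$ with strictly increasing levels is reduced.

\begin{lemma}\label{rays}
Let $n_0<n_1<\cdots$ and let $L_k$ be an infinite set of letters of level $n_k$. Suppose that the cardinals $|L_k|$ are nondecreasing with supremum $\mu$. Then there are $\mu^{\aleph_0}$ pairwise inequivalent rays with letters in $\bigcup_kL_k$.
\end{lemma}

\begin{proof}
Choose injections $b_k:L_0\times\cdots\times L_k\to L_k$. To $(l_k)\in\prod_kL_k$ assign the ray $b_0(l_0)\,b_1(l_0,l_1)\cdots$. The rays assigned to two distinct sequences have different letters of level $n_k$ for all large $k$, so they are inequivalent. Finally $\prod_k|L_k|=\mu^{\aleph_0}$ by \cite[Lemma 5.9]{Je}.
\end{proof}

\begin{theorem}\label{both}
For $\kappa\geq2$ the group $\pi_1(\GS_\kappa)$ is a saturated locally free group of cardinality $\kappa^{\aleph_0}$. For any nontrivial groups $G_n$, the group $\Ar(\{G_n\}_{n\in\omega})$ is a saturated locally free group of cardinality $(\limsup_n|G_n|)^{\aleph_0}$.
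\end{theorem}

\begin{proof}
Present the group as $\Gamma$ in the manner of Section \ref{words}. It is locally free by Proposition \ref{fine}. Put $\mu=\limsup_n|G_n|$ and $\lambda=\mu^{\aleph_0}$. In the cone case $\mu=\kappa+\aleph_0$, so $\lambda=\kappa^{\aleph_0}$. For large $N$ there are at most $\mu+\aleph_0$ letters of level at least $N$, and each element of $\Gamma$ is represented by a word in these letters. Words have countable domains, so $|\Gamma|\leq\lambda$.

We check the hypothesis of Proposition \ref{saturated}. In the cone case apply Lemma \ref{rays} with $L_k=G_k\setminus\bigcup_\alpha\langle a_{\alpha,k}\rangle$. This set has cardinality $\mu$ because $\kappa\geq2$, and no ray in such letters belongs to $\N$.

In the archipelago case $\N$ contains no rays at all. If $\mu$ is uncountable, choose $n_0<n_1<\cdots$ such that the $|G_{n_k}|$ are infinite and nondecreasing with supremum $\mu$, and apply Lemma \ref{rays}. If $\mu\leq\aleph_0$ then $\lambda=2^{\aleph_0}$. Fix a letter $g_n$ of each level and a family of $2^{\aleph_0}$ infinite subsets of $\omega$ with pairwise finite intersections. The rays $\prod_{n\in Z}g_n$, for $Z$ in this family, are pairwise inequivalent.

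So $\Gamma$ is $\lambda$-saturated. If $|\Gamma|<\lambda$, then taking $A=\Gamma$ and $B=\Gamma*\Z$ would give an embedding of $\Gamma*\Z$ in $\Gamma$ which is the identity on $\Gamma$. This is impossible, so $|\Gamma|=\lambda$ and $\Gamma$ is saturated.
\end{proof}

\begin{proof}[Proof of Theorems \ref{classification}, \ref{characterization} and \ref{universal}]
By Theorem \ref{both} and Proposition \ref{unique} (2), two of the groups in Theorem \ref{classification} are isomorphic exactly when their cardinalities agree, and these cardinalities are the ones in its statement. The same two results give Theorem \ref{characterization}. Subgroups of locally free groups are locally free, so Theorem \ref{universal} follows from Theorem \ref{both} and Proposition \ref{unique} (1).
\end{proof}

By Theorem \ref{universal} every cone group with $\kappa\geq2$, and hence every archipelago group of nontrivial groups, includes a copy of $\Q$. Together with Theorem \ref{countable}, this shows that each of them has cohomological dimension exactly $2$.

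\end{document}
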